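\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbf P}
\newcommand\EE{\mathbf E}
\newcommand\eps{\varepsilon}
\newcommand\La{\Lambda}
\newcommand\la{\lambda}
\newcommand\si{\sigma}
\newcommand\de{\delta}
\newcommand\ga{\gamma}
\newcommand\ka{\kappa}
\newcommand\om{\omega}
\newcommand\Om{\Omega}
\newcommand\mc{\mathcal}
\newcommand\mf{\mathfrak}
\newcommand\ms{\mathsf}
\newcommand\hh{\mathsf h}
\newcommand\ee{\mathsf e}
\newcommand\ip[1]{\langle #1\rangle}

\title{Phase Diagram and Fluctuations in the Asymptotically Singular Anderson Hamiltonian and Parabolic Model}
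\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\xi_\eps$ be a mollification at scale $\eps$ of Gaussian white noise on $\R^d$, $d=1,2,3$. We study the top Dirichlet eigenvalues of the Anderson Hamiltonian (AH) on $(-t,t)^d$ and the total mass of the parabolic Anderson model (PAM) at time $t$, both with noise $\xi_{\eps(t)}$. We obtain their first-order asymptotics for every function $\eps(t)\in(0,1]$, including the critical phase and arbitrarily fast decay. We then identify the fluctuations: the eigenvalues have Poisson statistics and the logarithm of the total mass has a Gumbel limit. For white noise in $d=2,3$, we compute the centering and the shape of the eigenfunctions. This settles two conjectures of Hsu and Labb\'e. The one on shapes is true, and the one on Poisson statistics is true after a diverging correction to the proposed centering.
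\end{abstract}

\section{Introduction}

\subsection{Continuous PAM and AH}

Given a random potential $\xi$ on $\R^d$, the parabolic Anderson model (PAM) is the equation $\partial_tu=\frac12\Delta u+\xi u$, and the Anderson Hamiltonian (AH) is its generator. At large times the solution is governed by a few remote regions where the AH has an unusually large local eigenvalue \cite{Konig}. We work with $d\in\{1,2,3\}$ and the following potentials.

\begin{definition}
Let $\xi$ be a white noise (WN) on $\R^d$, and let $\bar R$ be an even, compactly supported, H\"older continuous probability density. For $\eps>0$ put $\bar R_\eps=\eps^{-d}\bar R(\cdot/\eps)$, $R_\eps=\bar R_\eps*\bar R_\eps$, $R=R_1$, and
\[\xi_\eps=\xi*\bar R_\eps,\qquad A_\eps=\tfrac12\Delta+\xi_\eps,\qquad U_\eps(t)=\EE^0\Big[\exp\int_0^t\xi_\eps(B_s)\,ds\Big],\]
where $\EE^0$ averages over a Brownian motion $B$ started at $0$. We write $\La_1(W,\Om)\ge\La_2(W,\Om)\ge\cdots$ for the Dirichlet eigenvalues (min-max values) of $\frac12\Delta+W$ on $\Om$. We set $Q_r=(-r,r)^d$ and $D_r=\{|x|<r\}$.
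\end{definition}

\begin{problem}[Phase Diagram]\label{P1}
For an arbitrary $\eps(t)\in(0,1]$, find the growth rates of $\La_k(\xi_{\eps(t)},Q_t)$ and $\log U_{\eps(t)}(t)$ as $t\to\infty$.
\end{problem}
\begin{problem}[Fluctuations]\label{P2}
Find the limit laws of these quantities, in particular for WN.
\end{problem}

Problem \ref{P1} was introduced by Gaudreau Lamarre \cite{GL}. He solved it in the \emph{regular phase} $\eps(t)\gg(\log t)^{-1/(4-d)}$ and in part of the \emph{singular phase} $\eps(t)\ll(\log t)^{-1/(4-d)}$. In the latter, for $d=2,3$, he requires the H\"older exponent $h$ of $\bar R$ to exceed $d/4$, and
\begin{equation}\label{GLrange}
\eps(t)\gg(\log t)^{-\frac1{4-d}-\frac h{d(d+h)}}.
\end{equation}
The \emph{critical phase} between the two is left open there. Fixed $\eps$ is treated to second order in \cite{GKM}, and the annealed problem in \cite{GLGL}.

\subsection{AH/PAM with White Noise}

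For smooth $\bar R$ there are constants $C_\eps$, divergent when $d=2,3$, with the following property. For each $t$, as $\eps\to0$, the operator $A_\eps-C_\eps$ on $Q_t$ converges in probability in the norm resolvent sense \cite{Labbe}, and $U_\eps(t)e^{-tC_\eps}$ converges in probability \cite{HL1,HL2}. The limits $A$ and $U(t)$ are the AH and the total mass with WN. They are defined up to adding a constant to the potential.

First-order asymptotics for these objects are proved in \cite{Chen} for $d=1$, in \cite{CvZ,KPZ} for $d=2$, and by Hsu and Labb\'e \cite{HsuL} for the eigenvalues in all $d\le3$. In $d=1$, the eigenvalue fluctuations, the eigenfunctions and the sharp tails are known through the Riccati transform \cite{McKean,DL,KKY}. In $d=2,3$, \cite{HsuL} determines the exponent in the tail of the top eigenvalue up to a factor $1\pm\eta$. It also conjectures Poisson statistics and a deterministic shape for the eigenfunctions. To our knowledge, both conjectures were open in these dimensions. Results of this type on the lattice can be found in \cite{BK,CLZ}.

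\subsection{Main Results}

\subsubsection{The Phase Diagram}

\begin{definition}[Renormalization]\label{Dren}
Let $\ms g$ be the fundamental solution of $-\frac12\Delta$, that is, $-|x|$, $-\frac1\pi\log|x|$ or $\frac1{2\pi|x|}$. Let $\ms K$ be $\ms g$ times a smooth radial cutoff, so that $-\frac12\Delta\ms K=\de_0-\ms K_0$ with $\ms K_0\in C_0^\infty$. Put
\[X=\ms K*\xi_\eps,\qquad c'_\eps=\tfrac12\EE|\nabla X|^2,\qquad \ms W=\tfrac12|\nabla X|^2-c'_\eps.\]
Let $X'=\ms K*\ms W$ if $d=3$ and $X'=0$ otherwise. Finally, put $c''_\eps=\frac12\EE|\nabla X'|^2$, $c_\eps=c'_\eps+c''_\eps$ and $V_\eps=\xi_\eps-c_\eps$.
\end{definition}

Since $c'_\eps=\int R_\eps(\ms K-\ms K_0*\ms K)$, we have
\begin{equation}\label{cprime}
c'_\eps=\int R_\eps\,\ms g+\text{const}+o(1),\qquad\eps\to0.
\end{equation}
Together with \eqref{csecond}, this shows that $c_\eps$ is bounded for $d=1$, equivalent to $\frac1\pi\log\frac1\eps$ for $d=2$, and of order $1/\eps$ for $d=3$. We study
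\[\La_k(t)=\La_k(\xi_{\eps(t)},Q_t)-c_{\eps(t)},\qquad u(t)=U_{\eps(t)}(t)e^{-tc_{\eps(t)}}.\]

\begin{definition}[Variational Constant]
With $\mc E(\phi)=\int|\nabla\phi|^2$ and $\bar R_0=\de_0$, let
\begin{equation}\label{defM}
M_\eps(\rho)=\sup_{\|\phi\|_2=1}\Big(\rho\|\phi^2*\bar R_\eps\|_2-\tfrac12\mc E(\phi)\Big)=\sup_{\|h\|_2\le\rho}\La_1(h*\bar R_\eps,\R^d).
\end{equation}
Put $\rho_t=\sqrt{2d\log t}$, $m_t=M_{\eps(t)}(\rho_t)$ and $\ga_t=\rho_t\,\eps(t)^{(4-d)/2}$.
\end{definition}

\begin{theorem}[All Phases]\label{T1}
For every function $\eps(t)\in(0,1]$ and every $k\in\mathbb N$,
\[\frac{\La_k(t)}{m_t}\to1\qquad\text{and}\qquad\frac{\log u(t)}{t\,m_t}\to1\qquad\text{in probability.}\]
\end{theorem}

\begin{remark}
Let $\mf L_d=M_0(\sqrt{2d})$, which is the constant of \cite{GL}. By Lemma \ref{LM},
\[m_t\sim\begin{cases}\sqrt{2dR(0)}\,\eps(t)^{-d/2}\sqrt{\log t}&\text{if }\ga_t\to\infty\text{ (regular)},\\
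M_{\mf c}(\sqrt{2d})\,(\log t)^{2/(4-d)}&\text{if }\eps(t)(\log t)^{1/(4-d)}\to\mf c\in(0,\infty)\text{ (critical)},\\
\mf L_d\,(\log t)^{2/(4-d)}&\text{if }\ga_t\to0\text{ (singular)}.\end{cases}\]
In the first two cases $c_{\eps(t)}=o(m_t)$. In the third, the unrenormalized limits of \cite{GL} hold if and only if $c_{\eps(t)}=o(m_t)$. Thus the optimal replacement for \eqref{GLrange} is $\eps(t)=t^{-o(1)}$ when $d=2$ and $\eps(t)\gg(\log t)^{-2}$ when $d=3$, with no condition on $h$.
\end{remark}

\subsubsection{Fluctuations}

\begin{definition}
With $M'$ the right derivative of the convex function $M$, let
\[b_t=\frac{M'_{\eps(t)}(\rho_t)}{\rho_t},\qquad r_t=\frac{t\,b_t}{\sqrt{2m_t}},\qquad N_t(s)=\frac{\PP[\La_1(V_{\eps(t)},Q_{\log t})>s]}{|Q_{\log t}|},\]
and let $a_t(v)=\inf\{s:vN_t(s)\le1\}$. Let $\mc X_1>\mc X_2>\cdots$ be the points of a Poisson process with intensity $e^{-x}dx$, so that $\mc X_1$ is a standard Gumbel variable. We use two conditions.
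\begin{itemize}
\item[(S)] Either $\ga_t$ is bounded or $\bar R\in H^1(\R^d)$.
\item[(D)] No limit point of $\ga_t$ lies in the at most countable subset of $(0,\infty)$ where $M_1$ is not differentiable.
\end{itemize}
\end{definition}

\begin{theorem}[Fluctuations]\label{T2}
Let $\eps(t)\in(0,1]$ be arbitrary. Take $n=1$, or any $n\in\mathbb N$ if (S) holds. Then, in distribution,
\begin{equation}\label{T2a}
\big(-\log\big(|Q_t|N_t(\La_k(t))\big)\big)_{k\le n}\Rightarrow(\mc X_k)_{k\le n}.
\end{equation}
If (D) holds, then moreover
\begin{equation}\label{T2b}
\Big(\frac{\La_k(t)-a_t(|Q_t|)}{b_t}\Big)_{k\le n}\Rightarrow(\mc X_k)_{k\le n},\qquad
\frac{t^{-1}\log u(t)-a_t(d!\,|D_1|\,r_t^d)}{b_t}\Rightarrow\mc X_1.
\end{equation}
The variables in \eqref{T2b} are tight for every $n$ without either condition.
\end{theorem}

\begin{remark}
Condition (D) is automatic in the regular and singular phases. Condition (S) is automatic in the critical and singular phases, and for Lipschitz $\bar R$. We do not know whether they can be dropped in the remaining cases.
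\end{remark}

\subsubsection{White Noise}

Let $\ms Q$ be the positive radial $H^1$ solution of $\frac12\Delta\ms Q+\ms Q^3=\ms Q$. Put
\[\mf m=\|\ms Q\|_2^2,\qquad s_t=\mf L_d(\log t)^{2/(4-d)},\qquad \bar b_t=\frac{s_t^{d/2-1}}{\mf m},\qquad \alpha_2=\frac32-\frac{\mf m}{2\pi},\qquad\alpha_3=2.\]

\begin{theorem}[White Noise]\label{T3}
Let $d\in\{2,3\}$, and let $\La_k^A(t)$ and $\Psi_k$ be the eigenvalues and normalized eigenfunctions of $A$ on $Q_t$. There is $\mf C_d\in(0,\infty)$ such that for every $n$,
\begin{gather*}
\Big(\frac{\La^A_k(t)-s_t}{\bar b_t}-\log\big(2^d\mf C_ds_t^{\alpha_d}\big)\Big)_{k\le n}\Rightarrow(\mc X_k)_{k\le n},\\
\frac{t^{-1}\log U(t)-s_t}{\bar b_t}-\log\Big(d!\,|D_1|\,\mf C_ds_t^{\alpha_d}\big(\bar b_t/\sqrt{2s_t}\big)^d\Big)\Rightarrow\mc X_1.
\end{gather*}
If $x_k$ is a maximum point of $|\Psi_k|$, then in probability
\[s_t^{-d/4}|\Psi_k|\big(x_k+\cdot/\sqrt{s_t}\big)\to\ms Q/\sqrt{\mf m}\ \text{ in }L^2\cap L^\infty,\qquad s_t^{-1}\xi\big(x_k+\cdot/\sqrt{s_t}\big)\to\ms Q^2\ \text{ in }\mc D'(\R^d).\]
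\end{theorem}

The constant $\mf C_d$ is given by a regularized determinant (Section \ref{Sdet}). For $d=2$ it depends on the additive constant in the definition of $A$.

\begin{remark}
Up to the dilation that relates $-\Delta+\xi$ to our normalization, the last display is the second conjecture of \cite{HsuL}. Their first conjecture is the Poisson limit with $d/2$ in place of $\alpha_d$. We have $\alpha_3\ne3/2$. Also $\alpha_2<1$, that is, $\mf m>\pi$: in $d=2$ one has $\|\ms Q\|_4^4=\mc E(\ms Q)=2\mf m$, and the isoperimetric inequality gives
\[2\mf m=\|\ms Q^2\|_2^2<\tfrac1{4\pi}\|\nabla\ms Q^2\|_1^2\le2\mf m^2/\pi.\]
So in both dimensions the conjectured centering is off by order $\bar b_t\log\log t$.
\end{remark}

\subsection{Organization}

Section \ref{Sstrat} explains the method and Section \ref{Ssetup} collects the tools. The eigenvalue parts of Theorems \ref{T1} and \ref{T2} are proved in Section \ref{Seig}, and the total mass parts in Section \ref{Smass}. Section \ref{Swn} proves Theorem \ref{T3}. The appendix contains the variational and stochastic estimates.

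\section{Proof Strategy}\label{Sstrat}

\subsection{Eigenvalues}

The top eigenvalue on a box is a convex function of the noise. By Ehrhard's inequality, it has the law of $q(Z)$ with $Z$ standard normal and $q$ convex. This representation has been used to prove concentration inequalities \cite{PV,Val}. We use it differently: asymptotics of convex functions can be differentiated. The first-order estimate $q\sim M_\eps$ therefore gives $q'\sim M_\eps'$, which is the tail regularity needed for a Gumbel limit.

To prove $q\sim M_\eps$ uniformly in $\eps$, we use Gaussian isoperimetry to write an exceptional noise as a typical noise plus an $L^2$ function. The typical noise is removed by an exponential transform. This transform comes from \cite{HL1} and was applied to the AH in \cite{GUZ,MvZ}. Large boxes are reduced to independent cells as in \cite{GK,BK}.

\subsection{Total Mass}

We show that $\log u(t)$ equals $\max_r\{t\La_1(V_\eps,D_r)-\sqrt{2m_t}\,r\}$ up to $o(tb_t)$. The second term is the cost of travelling a distance $r$. Penalized maxima of this kind are familiar on the lattice \cite{HMS}. Here the cost must be computed uniformly in $\eps$, which we do with elliptic estimates.

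\subsection{White Noise}

The centering comes from a Laplace expansion around the translates of $\ms Q^2$. It is a rigorous version of the instanton calculation in the physics literature \cite{Cardy,BP,Yaida}. We handle translations with a mixture of likelihood ratios, as in \cite{SY}, and control the remainder with the stability inequality of Carlen, Frank and Lieb \cite{CFL}.

\section{Setup and Notation}\label{Ssetup}

\subsection{Basic Notations}

The constants $c,C,K$ may change from line to line and never depend on $t$ or $\eps$. We write $\|\cdot\|$ for the $L^2$ norm and $\Phi$ for the standard normal distribution function. ``Whp'' means with probability tending to one. The symbols $O_\PP$ and $o_\PP$ refer to tightness and convergence in probability. Note that $\xi_\eps$ has a range of dependence bounded uniformly in $\eps\le1$.

\subsection{Localization Bounds and Gaussian Inequalities}

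\begin{lemma}\label{IMS}
Let $\Om_i\subset\Om$ be open, and let $\la^{(k)}$ be the $k$-th largest of the numbers $\La_j(W,\Om_i)$. If the $\Om_i$ are disjoint, then $\La_k(W,\Om)\ge\la^{(k)}$. If there are Lipschitz functions $\chi_i$ vanishing on $\Om\setminus\Om_i$, with $\sum\chi_i^2=1$ and $\sum|\nabla\chi_i|^2\le2\eta$ on $\Om$, then $\La_k(W,\Om)\le\la^{(k)}+\eta$. In particular,
\begin{equation}\label{cubes}
\La_1(W,\Om)\le Cr^{-2}+\sup_{z\in r\Z^d}\La_1\big(W,\Om\cap(z+Q_r)\big).
\end{equation}
\end{lemma}

This is the IMS formula. It follows from the min-max principle, since $\phi\mapsto(\chi_i\phi)_i$ is an isometry and $\sum\mc E(\chi_i\phi)=\mc E(\phi)+\int\sum|\nabla\chi_i|^2\phi^2$.

\begin{lemma}\label{Gauss}
(1) \cite{Ehr}, \cite[Lemma 2.2]{Val}. A finite supremum of countably many affine functionals of $\xi$ has the law of $q(Z)$, with $Z$ standard normal and $q$ convex and nondecreasing.

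(2) \cite{Borell}. If $\PP[\xi\in\mc G]\ge\frac12$, then $\xi\in\mc G+\{h:\|h\|\le x\}$ with probability at least $\Phi(x)$. Moreover, by the Cameron--Martin formula, $\PP[\xi\in\mc G+h]\ge\Phi(-\|h\|)$ for every $h\in L^2$.
\end{lemma}

\subsection{The Variational Problem}

For $\ga=\rho\eps^{(4-d)/2}$, put $\Gamma_\eps(\rho)=M_\eps(\rho)/\max(1,\sqrt\ga)$. The next lemma is proved in Appendix \ref{AM}.

\begin{lemma}\label{LM}
(1) $M_\eps$ is convex and increasing, $M_\eps(0)=0$, and
\[M_\eps(\rho)=\eps^{-2}M_1(\ga)=\rho^{4/(4-d)}M_{\eps\rho^{2/(4-d)}}(1).\]
Moreover, $M_1(\ga)\sim M_0(1)\ga^{4/(4-d)}$ as $\ga\to0$ and $M_1(\ga)\sim\sqrt{R(0)}\,\ga$ as $\ga\to\infty$. Hence
\[\rho M'_\eps(\rho)\asymp M_\eps(\rho)\asymp\min(\rho^{4/(4-d)},\eps^{-d/2}\rho).\]
(2) If $\ga$ stays bounded or $\bar R\in H^1$, then $\La_2(h*\bar R_\eps,\Om)\le M_\eps(\rho)-c\Gamma_\eps(\rho)$ for all cubes $\Om$ and all $\|h\|\le\rho$.
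\end{lemma}

\subsection{The Exponential Transform}

Let $\mc Z(Y,V)=e^{2Y}(\frac12\Delta Y+\frac12\nabla Y\cdot\nabla Y+V)$. Then
\begin{equation}\label{conj}
e^Y(\tfrac12\Delta+V)(e^Yv)=\tfrac12\nabla\cdot(e^{2Y}\nabla v)+\mc Z(Y,V)v.
\end{equation}
Let $\|\mc Z\|_{-1}$ be the infimum of $\|F\|_\infty+\|f\|_\infty$ over all decompositions $\mc Z=\nabla\cdot F+f$ on the domain at hand. For $\si\in\mathbb C$, put
\[V^\si=\si\xi_\eps-\si^2c'_\eps-\si^4c''_\eps,\qquad Y^\si=\si X+\si^2X'.\]
The following is proved in Appendix \ref{AT}.

\begin{proposition}\label{PT}
There are stationary random variables $\Xi(z)\ge2$, $z\in\Z^d$, all of whose moments are bounded uniformly in $\eps\in(0,1]$, with the following properties. Let $\Om$ be a bounded open set, and let $\Xi(\Om)$ be the maximum of $\Xi(z)$ over the cubes $z+Q_1$ that meet $\Om$.
\begin{enumerate}
\item For $\de\in(0,\frac12]$ there is $Y\in C^2(\bar\Om)$ with $|Y|\le\de$ and $\|\mc Z(Y,V_\eps)\|_{-1}\le(\Xi(\Om)/\de)^K$.
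\item If $|\si|\le\Xi(\Om)^{-K}$, then $\|Y^\si\|_{C^{1/3}}+\|\mc Z(Y^\si,V^\si)\|_{-1}\le|\si|\,\Xi(\Om)^K$ on $\Om$.
\end{enumerate}
\end{proposition}

A union bound gives, for all $\nu,p>0$ and $r\ge1$,
\begin{equation}\label{Xi}
\PP[\Xi(Q_r)>r^\nu]\le C_{\nu,p}\,r^{-p}.
\end{equation}
In part (1) we have $|\ip{\mc Z,v^2}|\le\de\mc E(v)+(\Xi(\Om)/\de)^K\|v\|^2$ for $v\in H_0^1(\Om)$, with a larger $K$. By \eqref{conj} and the min-max principle, for bounded $W\ge0$ and small $\de$,
\begin{align}
\La_k(V_\eps+W,\Om)&\le(1+C\de)\,\La_k((1+C\de)W,\Om)^++(\Xi(\Om)/\de)^K,\label{up}\\
\La_1(V_\eps+W,\Om)&\ge(1-C\de)\,\La_1((1-C\de)W,\Om)-(\Xi(\Om)/\de)^K,\label{low}
\end{align}
where \eqref{low} holds when the eigenvalue on its right side is nonnegative.

\section{Eigenvalue Asymptotics}\label{Seig}

In Sections \ref{Seig} and \ref{Smass} we write $\eps,V,m,b,a,N$ for $\eps(t),V_{\eps(t)},m_t,b_t,a_t,N_t$. Put $\ell=\log t$ and $\ell'=\sqrt{\log t}$. By Lemma \ref{LM},
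\[c\sqrt{\log t}\le m\le C(\log t)^2,\qquad b\asymp m/\log t,\qquad \ell'^{-2}=o(b).\]
Let $q$ be the convex function that Lemma \ref{Gauss} associates with $\La_1(V,Q_\ell)$.

\subsection{Step 1. Quantiles}

\begin{proposition}\label{Pq}
Let $x\asymp\sqrt{\log t}$, $M=M_\eps(x)$ and $\Gamma=\Gamma_\eps(x)$. Then $q(x)=M+o(\Gamma)$. Under (S), we also have $\PP[\La_2(V,Q_\ell)>M-c\Gamma]\le\Phi(-x)$.
\end{proposition}
\begin{proof}
By \eqref{defM}, \eqref{cubes} and translation invariance, there is $h_*\ge0$ with $\|h_*\|\le x$ and $\La_1(h_**\bar R_\eps,Q_\ell)\ge M-C$. By Lemma \ref{Gauss}(2), it suffices to find a set $\mc G$ of probability at least $\frac12$ such that
\begin{itemize}
\item if $\xi\in\mc G+h$ with $\|h\|\le x$, then $\La_1(V,Q_\ell)\le M+o(\Gamma)$, and under (S) also $\La_2(V,Q_\ell)\le M-c\Gamma$;
\item if $\xi\in\mc G+h_*$, then $\La_1(V,Q_\ell)\ge M-o(\Gamma)$.
\end{itemize}
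Suppose first that $\ga=x\eps^{(4-d)/2}\ge1$. Then $1/\eps\le x^2$ and $\Gamma\ge c\eps^{-d/2}\sqrt x$. By Dudley's bound, with probability at least $\frac12$,
\[\sup_{Q_\ell}|V|\le C\eps^{-d/2}\sqrt{\log x}=o(\Gamma).\]
Take this event as $\mc G$, and use \eqref{defM} and Lemma \ref{LM}(2).

Suppose now that $\ga<1$, so that $\Gamma=M\ge cx$. Take $\de=x^{-\nu}$ and $\mc G=\{\Xi(Q_\ell)\le x^\nu\}$, with $\nu$ so small that $(\Xi/\de)^K\le\sqrt x$ on $\mc G$. Apply \eqref{up} with $W=|h|*\bar R_\eps$, together with \eqref{defM} and Lemma \ref{LM}. For the second property, apply \eqref{low}, noting that the factor $1-C\de$ in the potential changes the eigenvalue by $O(\de M)$.
\end{proof}

\subsection{Step 2. Regularity of the Tail}

\begin{lemma}\label{La}
Fix $\nu>0$. Uniformly in $t^\nu\le v\le t^{10}$, the function $a$ is locally Lipschitz and
\[a(v)\sim M_\eps(\sqrt{2\log v}),\qquad v\,a'(v)\asymp b.\]
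Under (D), $v\,a'(v)\sim b$ whenever $v=t^{d+o(1)}$.
\end{lemma}
\begin{proof}
We have $a(v)=q(x(v))$, where $\Phi(-x(v))=|Q_\ell|/v$. Here $x(v)\sim\sqrt{2\log v}$ and $vx'(v)\sim1/x(v)$. Proposition \ref{Pq} gives the first claim. By convexity,
\[\frac{q(x)-q(x/2)}{x/2}\le q'(x)\le\frac{q(2x)-q(x)}x.\]
Since $M_\eps(x/2)\le M_\eps(x)/2$, it follows that $q'(x)\asymp m/\rho_t$. This is the second claim.

For the last claim, pass to a subsequence along which $\ga_t\to\ga_\infty\in[0,\infty]$. The convex functions $\theta\mapsto q(\theta\rho_t)/m$ and $\theta\mapsto M_\eps(\theta\rho_t)/m$ have the same pointwise limit on $(0,\infty)$. This limit is $\theta^{4/(4-d)}$, $M_1(\theta\ga_\infty)/M_1(\ga_\infty)$ or $\theta$, according to the phase. Under (D) it is differentiable at $\theta=1$, with positive derivative. The derivatives of both functions at any points $\theta_t\to1$ therefore converge to this derivative. Hence $q'(x(v))\sim M'_\eps(\rho_t)=b\rho_t$.
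\end{proof}

For a set $\Om$, let $[\Om]$ be the volume of its $\ell'$-neighborhood.

\begin{lemma}\label{Lunion}
For $t^\nu\le v\le t^{10}$, we have $\PP[\La_1(V,\Om)>a(v)+C\ell'^{-2}]\le C[\Om]/v$.
\end{lemma}
\begin{proof}
Let $p=\PP[\La_1(V,Q_{\ell'})>a(v)]$. The cube $Q_\ell$ contains $n\ge c(\ell/\ell')^d$ translates of $Q_{\ell'}$ with independent potentials. Thus $1-(1-p)^n\le|Q_\ell|/v\le\frac12$, which gives $p\le C\ell'^d/v$. Now use \eqref{cubes} with $r=\ell'$ and a union bound.
\end{proof}

\begin{lemma}\label{Lminami}
Assume (S), and let $v=t^{d+o(1)}$. For every fixed $y$,
\[\PP[\La_2(V,Q_\ell)>a(v)-yb]=o(|Q_\ell|/v).\]
\end{lemma}
\begin{proof}
Let $x=x(v)$, let $M,\Gamma$ be as in Proposition \ref{Pq}, and put $\bar x=x(1+\eta\Gamma/M)$. Then $M_\eps(\bar x)\le M+C\eta\Gamma$. Since $\Gamma\ge M/\sqrt x$, we have $b=o(\Gamma)$. For small fixed $\eta$, Proposition \ref{Pq} applied at $x$ and at $\bar x$ therefore bounds the probability by
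\[\Phi(-\bar x)\le e^{-x(\bar x-x)}\Phi(-x)\le e^{-\eta x^{3/2}}|Q_\ell|/v.\qedhere\]
\end{proof}

\subsection{Step 3. Independent Cells}

The \emph{cells} are the cubes $z_i+Q_\ell$ with $z_i\in(2\ell+\ell')\Z^d$. Their top eigenvalues $\la_i$ are i.i.d.\ for large $t$, and $\PP[\la_i>a(v)]=|Q_\ell|/v$. Since $\ell'=o(\ell)$, the Poisson limit theorem gives, for any $r=t^{1+o(1)}$,
\begin{equation}\label{PPP}
\big\{\big(z_i/r,\,-\log(r^dN(\la_i))\big)\big\}_i\Rightarrow\text{a Poisson process on $\R^d\times\R$ with intensity }e^{-x}dz\,dx.
\end{equation}
By Lemma \ref{La}, under (D) the second coordinate can be replaced by $(\la_i-a(r^d))/b$.

\begin{proposition}\label{Pcells}
Let $\Om=Q_r$ or $D_r$ with $r=t^{1+o(1)}$. Let $\la_{(k)}$ be the $k$-th largest $\la_i$ among the cells contained in $\Om$. Then $\la_{(k)}=a(r^d)+O_\PP(b)$ and $\la_{(k)}\le\La_k(V,\Om)$. Moreover, $\La_k(V,\Om)\le\la_{(k)}+C\ell'^{-2}$ whp for $k=1$, and for every fixed $k$ under (S).
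\end{proposition}
\begin{proof}
The first two claims follow from \eqref{PPP} and Lemmas \ref{La} and \ref{IMS}.

Let $\Sigma$ be $\Om$ minus the closed cubes $z_i+\bar Q_{\ell-\ell'}$ of the cells contained in $\Om$. Then $[\Sigma]=o(r^d)$. Apply Lemma \ref{Lunion} with $v=([\Sigma]r^d)^{1/2}$. By Lemma \ref{La}, for every fixed $y$ we get $\La_1(V,\Sigma)\le a(r^d)-yb$ whp. Under (S), Lemma \ref{Lminami} and a union bound show that whp no cell in $\Om$ has a second eigenvalue above this level. The cells and $\Sigma$ carry a partition of unity with gradients $O(1/\ell')$, so Lemma \ref{IMS} gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2} for the eigenvalues]
Take $\Om=Q_t$. Since $\la_{(k)}\le\La_k(t)\le\La_1(t)$, we obtain
\[\La_k(t)=a(t^d)+O_\PP(b)=(1+o_\PP(1))m.\]
By Lemma \ref{La}, an error $o(b)$ in an eigenvalue changes $\log N$ by $o(1)$. So \eqref{T2a} and the first limit in \eqref{T2b} follow from \eqref{PPP} and Proposition \ref{Pcells}.
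\end{proof}

\begin{remark}\label{Reigf}
Assume (S), and let $\phi_{(k)}$ be the ground state of the cell that gives $\la_{(k)}$. Then the $k$-th eigenfunction on $Q_t$ is within $o_\PP(1)$ of $\pm\phi_{(k)}$ in $L^2$. Indeed, by \eqref{T2a} the gaps among $\La_1(t),\dots,\La_{k+1}(t)$ are of exact order $b$ in probability. The Rayleigh quotient of $\phi_{(k)}$ is $\La_k(t)-o_\PP(b)$. By induction, $\phi_{(k)}$ is asymptotically orthogonal to the first $k-1$ eigenfunctions. Expanding $\phi_{(k)}$ in the eigenbasis proves the claim.
\end{remark}

\section{Quenched Total Mass Asymptotics}\label{Smass}

Put $H=\frac12\Delta+V$, $\la(r)=\La_1(V,D_r)$ and $a_*=a(r_t^d)$. Note that $r_t=t^{1+o(1)}$ and $\sqrt{2m}\,r_t=tb=t^{1+o(1)}$. By Proposition \ref{Pcells}, for fixed $y>0$,
\begin{equation}\label{lay}
\la(yr_t)=a_*+O_\PP(b)=(1+o_\PP(1))m.
\end{equation}
By \eqref{Xi}, we may assume that $\Xi(D_{t^3})\le t^\nu$, with $\nu>0$ as small as we like.

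\subsection{Preliminary Estimates}

Fix a smooth radial $\chi$ supported in $D_{1/2}$ with $\|\chi\|=1$.

\begin{lemma}\label{Lloc}
Let $\la\ge0$, let $w\ge0$ be continuous and in $H^1(x+D_1)$, and put $n=\Xi(x+D_1)+\la$.
\begin{enumerate}
\item If $(\la-H)w\le g$ for a constant $g\ge0$, then $w(x)\le n^K(\|w\|_{L^2(x+D_1)}+g)$.
\item If $(\la-H)w=1$, then $w(x)\ge n^{-K}$.
\item If $(\la-H)w=0$ and $w>0$, then $|\log w-\log w(x)|\le n^K$ on $x+D_{1/2}$. Moreover, for $\de\in(0,\frac12]$,
\[|\nabla(\chi^2*\log w)(x)|\le e^{2\de}\sqrt{2\la}+(\Xi(x+D_1)/\de)^K.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Take $Y$ from Proposition \ref{PT}(1), write $\mc Z=\nabla\cdot F+f$, and put $v=e^{-Y}w$. By \eqref{conj},
\[e^Y(H-\la)w=\nabla\cdot\big(\tfrac12e^{2Y}\nabla v+Fv\big)-F\cdot\nabla v+(f-\la e^{2Y})v.\]
Take $\de=\frac12$. On balls of radius $n^{-K}$, the local maximum principle, the weak Harnack inequality and the Harnack inequality \cite[Theorems 8.17, 8.18, 8.20]{GT} hold for this operator with universal constants. This gives (1) and, by chaining, the first part of (3).

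For (2), let $\phi$ be $e^Y$ times a smooth bump on such a ball around $x$. Testing the equation against $\phi^2/w$ and completing the square gives
\[\int\phi^2/w\le\ip{\phi,(\la-H)\phi}\le n^K\|\phi\|^2.\]
By Jensen's inequality, $\int\phi^2w\ge n^{-K}\|\phi\|^2$. The weak Harnack inequality then gives (2).

For the gradient bound, take $x=0$ and general $\de$. Put $I^2=\int e^{2Y}\chi^2|\nabla\log v|^2$. Testing against $\chi^2/v$ gives
\[\tfrac12I^2=\la\int e^{2Y}\chi^2+\int e^{2Y}\chi\nabla\chi\cdot\nabla\log v-\ip{\mc Z,\chi^2}\le\la e^{2\de}+CI+C\|\mc Z\|_{-1}.\]
Hence $I\le e^\de\sqrt{2\la}+C+C\|\mc Z\|_{-1}^{1/2}$. Finally,
\[\nabla(\chi^2*\log w)(0)=\int\chi^2\nabla\log v-\int Y\nabla\chi^2,\]
which has norm at most $e^\de I+C$.
\end{proof}

\subsection{Lower Bound}

\begin{proposition}\label{Plow}
For fixed $y>0$, we have $t^{-1}\log u(t)\ge\la(yr_t)-yb-o_\PP(b)$.
\end{proposition}
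\begin{proof}
Let $r=yr_t$, and let $\Psi>0$ be the normalized ground state on $D_r$. By the Feynman--Kac formula,
\[u(t)\ge e^{t\la(r)}\Psi(0)/\|\Psi\|_\infty.\]
The extension of $\Psi$ by zero is a subsolution, so $\|\Psi\|_\infty\le t^K$ by Lemma \ref{Lloc}(1). It remains to show that $\log\Psi(0)\ge-(1+o_\PP(1))\sqrt{2m}\,r$.

Let $\Sigma=D_r\setminus\bar D_{r-4}$, so that $[\Sigma]=t^{d-1+o(1)}$. Lemma \ref{Lunion} with $v=t^{d-1/2}$ and Lemma \ref{La} give $\La_1(V,\Sigma)\le\la(r)-1$ whp. Let $\vartheta$ be the $1$-Lipschitz radial function that is $0$ on $D_{r-4}$ and $1$ outside $D_{r-3}$. Then
\[\|\vartheta\Psi\|^2\le\ip{\vartheta\Psi,(\la(r)-H)\vartheta\Psi}=\tfrac12\int|\nabla\vartheta|^2\Psi^2.\]
So at least half of the mass of $\Psi^2$ lies in $D_{r-3}$, and $\Psi(x)\ge t^{-K}$ for some $x\in D_{r-3}$.

Put $f=\chi^2*\log\Psi$. By Lemma \ref{Lloc}(3), on $D_{r-2}$ we have
\[|f-\log\Psi|\le\sqrt t,\qquad|\nabla f|\le e^{2\de}\sqrt{2\la(r)}+G.\]
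Here $\de$ is fixed, and the average of $G^{2d}$ over $D_r$ is $O_\PP(1)$ by Proposition \ref{PT}.

Integrate $\nabla f$ along the segments from $x$ to $x'$ and from $0$ to $x'$, and average over $x'\in D_{\de r}$. On either segment, the point with parameter $s\in(0,1)$ is uniform in a ball of radius $s\de r$. By H\"older's inequality, the mean of $G$ at that point is at most $(s\de)^{-1/2}O_\PP(1)$, which is integrable in $s$. Therefore
\[|f(x)-f(0)|\le(1+2\de)e^{2\de}\sqrt{2\la(r)}\,r+O_\PP(r).\]
Now use \eqref{lay} and $m\to\infty$, and let $\de\to0$.
\end{proof}

\subsection{Upper Bound}

Let $T_r$ be the exit time of $B$ from $D_r$, with $T_0=0$. Put
\[u_{r,r'}=\EE^0\big[e^{\int_0^tV(B_s)ds};\,T_r\le t<T_{r'}\big].\]

\begin{lemma}\label{Lagmon}
Let $3\le r\le r'$. Let $\psi$ be Lipschitz, with $\psi=0$ on $D_1$ and $\psi\ge\Theta$ outside $D_{r-2}$. Suppose that $\la\ge0$ and $\la\ge\La_1(V+\frac12|\nabla\psi|^2,D_{r'+2})+1/t$. Then, with $\ms p=(t+r'+\la+\Xi(D_{r'+2}))^K$,
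\[u_{0,r'}\le\ms p\,e^{\la t},\qquad u_{r,r'}\le\ms p\,e^{\la t-\Theta}.\]
\end{lemma}
\begin{proof}
On $D_{r'+2}$ with Dirichlet conditions, let $w_1=(\la-H)^{-1}1$ and $w_2=(\la-H)^{-1}\mathbf 1_{\{|x|>r-2\}}$. Then $\|w_1\|\le t|D_{r'+2}|^{1/2}$. Agmon's identity gives
\[\ip{e^{-2\psi}w_2,(\la-H)w_2}=\ip{e^{-\psi}w_2,(\la-H-\tfrac12|\nabla\psi|^2)e^{-\psi}w_2}\ge t^{-1}\|e^{-\psi}w_2\|^2,\]
so $\|e^{-\psi}w_2\|\le t|D_{r'+2}|^{1/2}e^{-\Theta}$. By Lemma \ref{Lloc},
\[\ms p^{-1}\le w_1\le\ms p\ \text{ on }\bar D_{r'},\qquad w_2\ge\ms p^{-1}\ \text{ on }\partial D_r,\qquad w_2(0)\le\ms p\,e^{-\Theta}.\]
The processes $e^{\int_0^s(V(B)-\la)}w_i(B_s)$ are supermartingales up to time $T_{r'}$. Hence $u_{0,r'}\le\ms p\,e^{\la t}w_1(0)$, and
\[u_{r,r'}\le\ms p\,e^{\la t}\,\EE^0\big[e^{\int_0^{T_r}(V(B)-\la)}w_1(B_{T_r})\big]\le\ms p^3e^{\la t}w_2(0).\]
Enlarging $K$ finishes the proof.
\end{proof}

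\begin{proposition}\label{Pup}
For each $\eta>0$ there is $y_*$ with the following property. If $\de\in(0,1)$, $y_j=j\de$ and $y_J\ge y_*$, then with probability at least $1-\eta-o(1)$,
\[t^{-1}\log u(t)\le\max_{1\le j\le J+1}\big(\la(y_jr_t)-y_jb\big)+4\de b.\]
\end{proposition}
\begin{proof}
\emph{The weight.} Let $\beta=1/(4J)$. Call a cube $z+Q_{\ell'}$, $z\in\ell'\Z^d$, \emph{bad} if its top eigenvalue exceeds $\beta m$. By Lemma \ref{La} and the convexity of $M_\eps$, there is $\nu\in(0,1)$ such that a cube is bad with probability at most $t^{-\nu}$.

Let $\varrho=t^{\nu/(4d)}$. A ball of radius $\varrho$ meets at most $t^{\nu/3}$ cubes, and each cube is independent of all but boundedly many others. A union bound then gives a constant $K'$ such that whp no ball of radius $\varrho$ centered in $D_{t^3}$ meets more than $K'$ bad cubes.

Let $\psi(x)$ be $\sqrt{2(1-2\beta)m}$ times the infimum, over paths from $0$ to $x$, of the length spent outside $D_1$ and the bad cubes. A piece of path that starts in $D_{t^3}$ and moves a distance $\varrho$ has such length at least $\varrho-CK'\ell'$. Hence, for large $t$ and $\de r_t\le r\le t^2$,
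\[\psi\ge(1-2\beta)\sqrt{2m}\,r\qquad\text{outside }D_{r-2}.\]
We have $\nabla\psi=0$ on bad cubes and $\frac12|\nabla\psi|^2\le(1-2\beta)m$ everywhere. So \eqref{cubes} and \eqref{lay} give, whp for all $r'\ge\de r_t$,
\[\La_1(V+\tfrac12|\nabla\psi|^2,D_{r'+2})\le\max\big(\la(r'+2),(1-\beta)m\big)+C\ell'^{-2}=\la(r'+2)+o(b).\]

We now split $u(t)$ into terms $u_{r,r'}$, using the radii $y_jr_t$ for $j\le J$ and $2^iy_Jr_t$ for $i\ge1$. When $r\le t^2$, the factor $\ms p$ in Lemma \ref{Lagmon} is $e^{o(tb)}$.

\emph{Near terms.} For $1\le j\le J$, Lemma \ref{Lagmon} gives
\[t^{-1}\log u_{y_{j-1}r_t,\,y_jr_t}\le\la(y_{j+1}r_t)-(1-2\beta)y_{j-1}b+o(b)\le\la(y_{j+1}r_t)-y_{j+1}b+3\de b.\]

\emph{Intermediate terms.} Let $r=yr_t\le t^2$ with $y=2^iy_J$, $i\ge0$. Use Lemma \ref{Lunion} with $v=yr^d$, and Lemma \ref{La}. With probability at least $1-C/y_J$, we have $\la(3r)\le a_*+Cb\log y$ for all these $r$. The terms $u_{r,2r}$ then sum to at most
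\[\sum_y\exp\big(ta_*+tb(C\log y-y/2)\big)\le\exp(ta_*-tby_J/4),\]
if $y_*$ is large. The maximum in the statement is at least $\la(r_t)-2b=a_*-O_\PP(b)$. So for large $y_*$, these terms are negligible with probability at least $1-\eta$.

\emph{Far terms.} Let $r=2^iy_Jr_t>t^2$. By \eqref{Xi} and \eqref{up}, whp $\Xi(D_{3r})$ and $\la(3r)$ are at most $r^{1/4}$ for all these $r$. Lemma \ref{Lagmon} with $\psi=(|x|-1)^+$ gives $u_{r,2r}\le r^Ke^{2tr^{1/4}-r}$. These terms sum to $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2} for the total mass]
Propositions \ref{Plow} and \ref{Pup} and \eqref{lay} give $t^{-1}\log u(t)=a_*+O_\PP(b)$. This proves Theorem \ref{T1} and the tightness claim.

Assume (D). Apply \eqref{PPP} with $r=r_t$, and Proposition \ref{Pcells} with $k=1$. The variables $(\la(y_jr_t)-a_*)/b$ converge jointly to the maxima of $x$ over the Poisson points $(z,x)$ with $|z|<y_j$. Letting $\de\to0$ and $y_J\to\infty$, we get
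\[\frac{t^{-1}\log u(t)-a_*}b\Rightarrow\max_{(z,x)}(x-|z|).\]
The limit has the law of $\mc X_1+\log\int e^{-|z|}dz=\mc X_1+\log(d!\,|D_1|)$. Lemma \ref{La} converts this constant into the centering in \eqref{T2b}.
\end{proof}

\section{White Noise}\label{Swn}

In this section $d\in\{2,3\}$ and $\bar R$ is smooth. Put $\hh_y=\ms Q(\cdot-y)^2$ and $\ka=\|\hh_0\|$. The Pohozaev identity gives $\mf m=(1-d/4)\ka^2$. By \cite[Theorem 2.1]{CFL}, the optimal potentials in \eqref{defM} for $\eps=0$ are the functions
\[\mc M=\{\mu\,\hh_0(\sqrt\mu(\cdot-y)):\mu>0,\ y\in\R^d\},\]
and the function with parameter $\mu$ has top eigenvalue $\mu$. In particular $M_0(\ka)=1$ and $\frac12\ka^2s_t^{2-d/2}=d\log t$. The main step is the following.

\begin{proposition}\label{Psharp}
If $\eps(t)\le(\log t)^{-100}$ and $s\asymp s_t$, then
\[N_t(s)\sim\mf C_d\,s^{\alpha_d}\exp\big(-\tfrac12\ka^2s^{2-d/2}\big).\]
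\end{proposition}

\subsection{Rescaling}

Dilate space by $\sqrt s$. Put $\si=s^{-(4-d)/4}$, $L=\ell\sqrt s$ and $\eps'=\eps\sqrt s$. Then $c\si^{-2}\le L\le C\si^{-4}$ and $\eps'\le\si^{10}$. The event $\{\La_1(V_\eps,Q_\ell)>s\}$ becomes
\[\mc A=\{\La_1(V^\si,Q_L)>1+\si^2\theta\},\qquad\si^2\theta=c_\eps/s-\si^2c'_{\eps'}-\si^4c''_{\eps'},\]
where $V^\si$ is built from a white noise mollified at scale $\eps'$. By \eqref{cprime} and \eqref{csecond}, $\theta=\frac1{2\pi}\log s+o(1)$ if $d=2$, and $\theta$ converges if $d=3$. We will prove that, for a constant $\mf c\in(0,\infty)$,
\begin{equation}\label{goal}
\PP[\mc A]\sim\mf c\,|Q_L|\,\si^{1-d}\exp\big(-\ka^2/(2\si^2)-\mf m\theta\big).
\end{equation}
Since $|Q_L|=s^{d/2}|Q_\ell|$ and $\si^{1-d}=\sqrt s$ in both dimensions, this gives Proposition \ref{Psharp}. Until the end of Section \ref{Sdet}, we write $\eps$ for $\eps'$.

\subsection{Stability and Perturbation Theory}

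\begin{lemma}\label{Lstab}
If $f\in L^2$, $|x|\le c$ and $\La_1(f,\R^d)\ge1+x$, then
\[\|f\|^2\ge\ka^2+2\mf mx-Cx^2+c\inf_y\|f-\hh_y\|^2.\]
\end{lemma}
\begin{proof}
We may assume $\|f\|\le2\ka$. Let $\la=\La_1(f,\R^d)$. In our normalization, \cite[Theorem 2.2(i)]{CFL} with $\ga=2-d/2$ implies
\[\ka^2\la^{2-d/2}\le\|f^+\|^2-c\operatorname{dist}(f^+,\mc M)^2.\]
Hence $\|f\|^2\ge\ka^2\la^{2-d/2}+c\Delta_0^2$, where $\Delta_0=\operatorname{dist}(f,\mc M)$. Since $\La_1$ is Lipschitz on bounded subsets of $L^2$, a closest element of $\mc M$ has $|\mu-\la|\le C\Delta_0$. Therefore
\[\inf_y\|f-\hh_y\|^2\le C\big(\Delta_0^2+x^2+(\la-1-x)\big).\]
To conclude, use $\ka^2\la^{2-d/2}\ge\ka^2+2\mf mx-Cx^2+c(\la-1-x)$.
\end{proof}

Put $\ee=\si^{-1/100}$, $\ee'=\si^{-1/10}$ and $Q^+=Q_{L+\sqrt L}$. Fix $z\in Q^+$; all estimates below are uniform in $z$. Call $(y,\Om)$ \emph{admissible} if $y\in z+\si^2\Z^d$, $\Om\in\{Q_L,Q_{3L}\}$ and $y+Q_{\sqrt L/2}\subset\Om$. For such a pair, the top eigenvalue of $\frac12\Delta+\hh_y$ on $\Om$ is $1+O(e^{-c\sqrt L})$ and has a uniform gap. Its ground state $\phi_{y,\Om}$ is within $O(e^{-c\sqrt L})$ of $\ms Q(\cdot-y)/\sqrt{\mf m}$ in $H^1$. Both facts follow by cutting off $\ms Q$, which decays exponentially.

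Let $\mc G$ be the set of noise realizations $\om$ such that
\begin{itemize}
\item $\Xi(Q_{3L})^K\le\ee$, with $K$ from Proposition \ref{PT};
\item $|\ip{\om,\partial^\alpha\hh_y}|\le\ee$ for $|\alpha|\le2$, and $\|\om\|_{H^{-2}(y+Q_1)}\le\ee$, for all $y\in Q_{3L}$;
\item $|\ip{\om*\bar R_\eps,\phi_{y,\Om}^2}-\ip{\om,\hh_y}/\mf m|\le\si^2$ for all admissible $(y,\Om)$.
\end{itemize}
The Gaussian variables in the last condition have standard deviation $O(\si^{10})$. So $\PP[\mc G]\to1$ by \eqref{Xi} and union bounds. By \eqref{conj} and Proposition \ref{PT}(2), for $\om\in\mc G$ and $\|g\|\le C$,
\begin{equation}\label{crude}
\La_1(g+V^\si(\om),Q_L)\le\La_1(g,Q_L)^++O(\si\ee).
\end{equation}

\begin{lemma}\label{Lpert}
There is $\eta>0$ such that the following holds for $\om\in\mc G$.

(1) If $(y,\Om)$ is admissible and $\|g-\hh_y\|\le\eta$, then
\[\La_1(g+V^\si(\om),\Om)=\La_1(g,\Om)+\tfrac\si{\mf m}\ip{\om,\hh_y}+O(\si\ee\|g-\hh_y\|+\si^2\ee^2).\]
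(2) If $(z,\Om)$ is admissible and $\tilde\xi=\om+k$ with $\|k\|\le C\ee'$, then
\[\La_1(\hh_z+V^\si(\tilde\xi),\Om)=1+\tfrac\si{\mf m}\ip{\tilde\xi,\hh_z}+\si^2\mc Q(\tilde\xi)+O(\si^3\ee'^3),\qquad\mc Q(\tilde\xi)=\ip{\phi\tilde\xi_\eps,G\phi\tilde\xi_\eps}-c'_\eps.\]
Here $\phi=\phi_{z,\Om}$, and $G\ge0$ is the reduced resolvent of $\frac12\Delta+\hh_z$ on $\Om$ at its top eigenvalue. Moreover, $\mc Q=O(\ee'^2)$, and $\mc Q$ is $O(\ee')$-Lipschitz in $k$.
\end{lemma}
\begin{proof}
For complex $\zeta,g,\la$, consider the operator
\[e^{Y^\zeta}(\tfrac12\Delta+g+V^\zeta(\om)-\la)e^{Y^\zeta}:H_0^1(\Om)\to H^{-1}(\Om).\]
It is holomorphic in $(\zeta,g,\la)$. By \eqref{conj}, Proposition \ref{PT}(2) and the embedding $H^1\subset L^4$, it differs from $\frac12\Delta+\hh_y-\la$ by $O(|\zeta|\ee+\|g-\hh_y\|)$ in norm, for bounded $\la$.

Take the Schur complement with respect to $\phi_{y,\Om}$ and use the uniform gap. For a fixed small $\eta$, this shows that $\La_1(g+V^\zeta(\om),\Om)$ extends to a bounded holomorphic function on
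\[\{|\zeta|<2\eta/\ee,\ \|g-\hh_y\|<2\eta\}.\]
Since $\om*\bar R_\eps$ is bounded on $\Om$, the Taylor coefficients in $\zeta$ are given by the usual Rayleigh--Schr\"odinger formulas. Cauchy's estimates and the last condition in $\mc G$ give (1). For (2), substitute $g=\hh_z+\zeta\,k*\bar R_\eps$. The resulting function is holomorphic and bounded for $|\zeta|<c/\ee'$, and Cauchy's estimates in $\zeta$ and $k$ apply.
\end{proof}

\subsection{Localization Near One Translate}

Put $\rho=\ka/\si$, $l(y)=\ip{\xi,\hh_y}/\si$ and $\mc S=\int_{Q^+}e^{l(y)}dy$. By the Cameron--Martin formula,
\[\PP[\mc A]=\int_{Q^+}I(z)\,dz,\qquad I(z)=\EE[\mathbf 1_{\mc A}e^{l(z)}/\mc S]=e^{\rho^2/2}\,\EE_z[\mathbf 1_{\mc A}/\mc S],\]
where under $\PP_z$ the field $\tilde\xi=\xi-\hh_z/\si$ is a white noise. Let $r$ be one plus the $L^2$ distance from $\tilde\xi$ to $\mc G$. By Lemma \ref{Gauss}, $\PP_z[r>1+x]\le e^{-x^2/2}$.

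\begin{lemma}\label{Lfar}
On $\mc A$, we have $1/\mc S\le\exp(-\rho^2+\frac{1-c}2r^2+C\ee^2)$.
\end{lemma}
\begin{proof}
Write $\xi=\om+f/\si$ with $\om\in\mc G$ and $\|f-\hh_z\|\le\si r$. Put $g=f*\bar R_\eps$. Then $\mc A$ says that $\La_1(g+V^\si(\om),Q_L)>1+\si^2\theta$. By convexity and translation invariance, $\La_1(f,\R^d)\ge\La_1(g,\R^d)$.

Let $y$ minimize $\Delta=\|f-\hh_y\|$ over $(z+\si^2\Z^d)\cap Q^+$, so that $\Delta\le\si r$. We claim that
\begin{equation}\label{key}
\|f\|^2\ge\ka^2-2\si\ip{\om,\hh_y}+c\Delta^2-C\si^2\ee^2.
\end{equation}
We use the following observation. If $f$ is within a small constant of some $\hh_{y'}$, then \eqref{crude} forces $\La_1(\hh_{y'},Q_L)\ge\frac12$, so $y'$ is within distance $C$ of $Q_L$. In that case $\Delta\le\|f-\hh_{y'}\|+C\si^2$. We may assume that $\eta$ is smaller than this constant.

Suppose that $\Delta\le\eta/2$. Then $\|g-\hh_y\|\le\Delta+C\eps$. Lemma \ref{Lpert}(1) with $\Om=Q_{3L}$ gives
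\[\La_1(f,\R^d)\ge1-\tfrac\si{\mf m}\ip{\om,\hh_y}-C(\si\ee\Delta+\si^2\ee^2).\]
Lemma \ref{Lstab} and the observation yield \eqref{key}.

Suppose that $\Delta>\eta/2$. If $\|f\|\le2\ka$, then $\La_1(f,\R^d)\ge1-o(1)$ by \eqref{crude}. By the observation, $f$ is at distance at least $\eta/4$ from every $\hh_{y'}$. So $\|f\|^2\ge\ka^2+c$ by Lemma \ref{Lstab}, and this is also true if $\|f\|>2\ka$. Since $\Delta\le\|f\|+\ka$, we get $\|f\|^2\ge\ka^2+c\Delta^2$. As $\si\ee=o(\Delta^2)$, \eqref{key} follows.

By \eqref{key},
\[l(y)=\frac{\ip{\om,\hh_y}}\si+\frac{\|f\|^2+\ka^2-\Delta^2}{2\si^2}\ge\rho^2-\frac{1-c}2r^2-C\ee^2.\]
The function $l$ is $Cr\si^{-2}$-Lipschitz, so $\mc S\ge c(\si^2/r)^de^{l(y)}$. The polynomial factor is absorbed by adjusting the constants.
\end{proof}

Consequently, the event $\{r>\ee'\}$ contributes at most $\exp(-\rho^2/2-c\ee'^2)$ to $I(z)$. This is negligible in \eqref{goal}.

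\subsection{The Laplace Expansion}

Assume now that $r\le\ee'$ and that $\mc A$ holds. As above, $z$ is then within distance $C$ of $Q_L$. Put $\beta=\|\partial_1\hh_0\|^2$, and define independent standard Gaussians and a projection of the noise by
\[Z_0=\ip{\tilde\xi,\hh_z}/\ka,\qquad Z'=\ip{\tilde\xi,\nabla\hh_z}/\sqrt\beta,\qquad\tilde\xi^\perp=\tilde\xi-Z_0\hh_z/\ka.\]
We have
\[l(z+x)=\rho^2+\rho Z_0-\frac{\|\hh_x-\hh_0\|^2}{2\si^2}+\frac{\ip{\tilde\xi,\hh_{z+x}-\hh_z}}\si.\]
For $|x|\le\si\ee'^2$, the last two terms equal $-\beta|x|^2/(2\si^2)-\sqrt\beta\,x\cdot Z'/\si+O(\si\ee'^5)$. For larger $|x|$, their sum is at most $-c\min(|x|^2,1)/\si^2$. Since $|Z'|\le C\ee'$,
\begin{equation}\label{S}
\mc S=(1+o(1))(2\pi\si^2/\beta)^{d/2}\exp\big(\rho^2+\rho Z_0+|Z'|^2/2\big).
\end{equation}
Replacing $\hh_z*\bar R_\eps$ by $\hh_z$ changes eigenvalues by $O(\eps)$. Also $\mc Q(\tilde\xi)-\mc Q(\tilde\xi^\perp)=O(\ee'|Z_0|)$. By Lemma \ref{Lpert}(2), for admissible $(z,\Om)$, the inequality $\La_1(V^\si(\xi),\Om)>1+\si^2\theta$ therefore takes the form
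\begin{equation}\label{event}
\rho Z_0>\mf m\big(\theta-\mc Q(\tilde\xi^\perp)\big)+O(\si\ee'^3).
\end{equation}
For an upper bound on $I(z)$, use $\Om=Q_{3L}$. Insert \eqref{S} and \eqref{event}, drop the constraint on $r$, and integrate out $Z_0$ using
\[\EE[e^{-\rho Z_0};\,\rho Z_0>x]\le e^{-x}/(\sqrt{2\pi}\rho).\]
For a lower bound, take $z\in Q_{L-\sqrt L}$ and $\Om=Q_L$. Restrict to $|Z_0|\le1$ and $\operatorname{dist}(\tilde\xi^\perp,\mc G)\le\ee'/2$; the latter event has probability tending to one. There the threshold in \eqref{event} is $o(\rho)$, so the last inequality is asymptotically an equality.

Let $\mc W=\exp(\mf m\mc Q(\tilde\xi^\perp)-|Z'|^2/2)$. We show next that $\mc W$ is uniformly integrable, and that $\EE\mc W\to\mf w\in(0,\infty)$ along any sequence of admissible $(z,\Om)$. Given this, the two bounds match. Since $|Q^+|\sim|Q_{L-\sqrt L}|$, we obtain \eqref{goal} with
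\[\mf c=\frac{(\beta/2\pi)^{d/2}\,\mf w}{\sqrt{2\pi}\,\ka}.\]

\subsection{The Determinant}\label{Sdet}

Translate so that $z=0$ and $\Om$ exhausts $\R^d$. Let $\Pi_0$ be the orthogonal projection onto $\hh_0^\perp$, and $\Pi'$ the one onto the span of the $\partial_i\hh_0$. Then
\[\log\mc W=\tfrac12\ip{\tilde\xi,(\Pi_0\mc K_\eps\Pi_0-\Pi')\tilde\xi}-\mf mc'_\eps,\]
where $\mc K_\eps$ is the operator $2\mf m\,\phi G\phi$ composed on both sides with convolution by $\bar R_\eps$.

Let $\la$ be the top eigenvalue on $\Om$, $\Pi$ its eigenprojection, and $G^0=(\la-\frac12\Delta_\Om)^{-1}$. A direct computation gives
\[G=G^0+G^0\big(\hh_0-\Pi\hh_0-\hh_0\Pi+\hh_0G\hh_0\big)G^0.\]
The middle factor converges strongly. Since $d\le3$, the operator $\phi G^0$ converges in Hilbert--Schmidt norm. So the contribution of the second term to $\mc K_\eps$ converges in trace norm, and $\mc K_\eps\to\mc K=2\ms QG_\infty\ms Q$ in Hilbert--Schmidt norm. Here $G_\infty$ is the reduced resolvent on $\R^d$.

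The contribution of $G^0$ to $\frac1{2\mf m}\operatorname{Tr}\mc K_\eps$ is
\[\iint\phi(x)G^0(x,x')\phi(x')R_\eps(x-x')\,dx\,dx'.\]
The kernel $G^0$ differs from the whole-space kernel by at most $Ce^{-c\de(x)}/\de(x)$, where $\de(x)=\operatorname{dist}(x,\partial\Om)$. By Hardy's inequality and the $H^1$ convergence of $\phi$, this difference contributes $o(1)$. The whole-space kernel equals $\ms g(x-x')+\text{const}+o(1)$ near the diagonal, and $\int\phi(x)\phi(x+x')dx=1+O(|x'|^2)$. By \eqref{cprime}, the double integral is therefore $c'_\eps+\text{const}+o(1)$. Hence $\EE\log\mc W$ converges to a limit $\mf t$.

Differentiating the equation for $\ms Q$ gives $G_\infty(\ms Q\,\partial_i\hh_0)=\partial_i\ms Q$, so $\mc K\partial_i\hh_0=\partial_i\hh_0$. For $k$ orthogonal to $\hh_0$ and to the $\partial_i\hh_0$, second-order perturbation theory gives
\[\La_1(\hh_0+\tau k,\R^d)=1+\tau^2\ip{k,\mc Kk}/(2\mf m)+O(\tau^3).\]
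Lemma \ref{Lstab} with $\tau\to0$ then yields $\ip{k,\mc Kk}\le(1-c)\|k\|^2$. Thus $\Pi_0\mc K\Pi_0-\Pi'\le1-c$. By the formula for exponential moments of Gaussian quadratic forms, $\mc W$ is bounded in $L^p$ for some $p>1$, and
\[\EE\mc W\to\mf w=e^{\mf t}\,{\det}_2\big(1-\Pi_0\mc K\Pi_0+\Pi'\big)^{-1/2}\in(0,\infty).\]
This completes the proof of Proposition \ref{Psharp}.

\subsection{Proof of Theorem \ref{T3}}

By \eqref{conj} and Proposition \ref{PT}, $\La_1(V_\eps,Q_1)$ is tight in $\eps$. So $C_\eps-c_\eps$ is bounded. Adding a constant to $A$, we may assume that $C_\eps-c_\eps\to0$ along some sequence $\eps\to0$. Such a constant only changes $\mf C_2$, because $\bar b_t$ is constant for $d=2$ and diverges for $d=3$.

For each $t$, we may take $\eps(t)\le(\log t)^{-100}$ in this sequence as small as we like. It is therefore enough to prove the limit laws for such $\eps(t)$. Conditions (S) and (D) hold, $m_t\sim s_t$ and $b_t\sim\bar b_t$. If $|\log(v/t^d)|=O(\log\log t)$, then Proposition \ref{Psharp} gives
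\[a_t(v)=s_t+\bar b_t\log\big(\mf C_d\,v\,t^{-d}s_t^{\alpha_d}\big)+o(\bar b_t).\]
The two limit laws now follow from \eqref{T2b}.

We turn to the shapes. The proof of \eqref{goal} shows the following. Outside a subset of $\mc A$ of probability $o(\PP[\mc A])$, there is $z\in Q_{L-\sqrt L}$ such that
\[\si\xi=\hh_z+\si\om+\si k,\qquad\om\in\mc G,\quad\|k\|\le\ee'.\]
In that case $\si\xi(z+\cdot)$ is close to $\ms Q^2$ in $H^{-2}_{\rm loc}$. By the perturbation argument of Lemma \ref{Lpert}, the ground state is close to $\ms Q(\cdot-z)/\sqrt{\mf m}$ in $L^2$.

Apply this with $s=a_t(t^d)-yb_t$, for large fixed $y$. By a union bound, whp every cell of $Q_t$ with $\la_i>s$ has this structure. By Remark \ref{Reigf} and norm resolvent convergence, both shape limits hold around some random point, the first one in $L^2$.

It remains to prove uniform convergence. Fix a cube of side one in the rescaled variables. By Lemma \ref{Gauss}, for large $C$ and with probability $1-O(t^{-2d})$, the rescaled noise is $\om+f/\si$ with $\|f\|\le C$ and $\Xi^K\le\ee$ for $\om$ near that cube. So whp this holds for all cubes of a grid covering $Q_t$. By \eqref{conj}, on each of them $e^{-Y^\si}$ times the rescaled eigenfunction solves a uniformly elliptic equation in divergence form. Its lower-order coefficients are bounded, except for a potential bounded in $L^2$.

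Since $2>d/2$, the interior and boundary estimates of De Giorgi and Stampacchia \cite{Stamp} bound the H\"older norm of the rescaled eigenfunction by a constant. This bound passes to the limit $\eps\to0$. Hence the $L^2$ convergence is also uniform. As $\ms Q$ has a unique maximum, $x_k$ is within $o_\PP(s_t^{-1/2})$ of the random point above, and we may recenter at $x_k$.\qed

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{LM}}\label{AM}

(1) Convexity is clear, and the scaling identities follow by dilating $\phi$. By Young's inequality and the Gagliardo--Nirenberg inequality, $M_\eps(1)\le M_0(1)\in(0,\infty)$. Test functions give $M_\eps(1)\to M_0(1)$ as $\eps\to0$. Similarly, $M_1(\ga)\le\sqrt{R(0)}\ga$, and concentrated test functions give the asymptotics at infinity. The remaining claims follow from these and convexity.

(2) A second eigenfunction changes sign. Its normalized positive and negative parts $f,g$ satisfy $fg=0$, and both have Rayleigh quotient $\La_2$.

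\emph{Bounded $\ga$.} By scaling, take $\rho=1$ and $\eps$ bounded, so that $M_\eps(1)\asymp1$. Suppose that $\La_2\ge M_\eps(1)-o(1)$ along a sequence. Then $f$ and $g$ are bounded in $H^1$. With $F=f^2*\bar R_\eps$,
\[\|F\|\ge\ip{h,F}\ge\tfrac12\mc E(f)+M_\eps(1)-o(1)\ge\|F\|-o(1).\]
So $\|F\|\asymp1$ and $F/\|F\|-h\to0$ in $L^2$. The same holds for $g$.

Since $\|f\|_4\ge c$, after translations a subsequence of $f$ converges weakly in $H^1$ to a nonzero limit \cite[Theorem 8.10]{LL}. We may assume that $g$ converges weakly and that $\eps$ converges. The limits satisfy $fg=0$ and $(\alpha f^2-\alpha'g^2)*\bar R_\eps=0$ for some $\alpha,\alpha'>0$. The Fourier transform of $\bar R_\eps$ is analytic, so $\alpha f^2=\alpha'g^2$. This forces $f=0$, a contradiction.

\emph{Large $\ga$ and $\bar R\in H^1$.} Take $\eps=1$. The function
\[w(x)=R(0)-R(x)=\tfrac12\|\bar R-\bar R(\cdot-x)\|^2\]
satisfies $w(x)\asymp\min(|x|^2,1)$ and $w(x)\sim\frac12x^\top\Sigma x$ at $0$, with $\Sigma$ positive definite. Let $e_1<e_2$ be the two lowest eigenvalues of $-\frac12\Delta+x^\top\Sigma x/(2\sqrt{R(0)})$. Testing with its ground state at scale $\ga^{-1/4}$ gives
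\[\ga\sqrt{R(0)}-M_1(\ga)\le(e_1+o(1))\sqrt\ga.\]
On the other hand, put $\mu=(f^2+g^2)/2$. Then $\La_2\le\ga\|\mu*\bar R\|-\frac14(\mc E(f)+\mc E(g))$. After dilating $f$ and $g$ by $\ga^{1/4}$, this gives
\[\frac{\ga\sqrt{R(0)}-\La_2}{\sqrt\ga}\ge\frac{\mc E(f)+\mc E(g)}4+\frac1{2\sqrt{R(0)}}\iint\sqrt\ga\,w\big(\ga^{-1/4}(x-x')\big)\mu(x)\mu(x')\,dx\,dx'.\]
Consider a sequence $\ga\to\infty$ along which the left side is bounded. Then $\mu$ is tight up to translations, and a subsequence of $(f,g)$ converges in $L^2$ to an orthonormal pair. Center the limit of $\mu$. By Fatou's lemma, the lower limit of the right side is at least the average of the oscillator energies of the pair. This average is at least $(e_1+e_2)/2$. Hence $\La_2\le M_1(\ga)-c\sqrt\ga$ for large $\ga$.\qed

\subsection{Proof of Proposition \ref{PT}}\label{AT}

Put $T=\nabla X\cdot\nabla X'$ and $S=\frac12|\nabla X'|^2-c''_\eps$. Definition \ref{Dren} gives
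\[Z^\si:=\tfrac12\Delta Y^\si+\tfrac12\nabla Y^\si\cdot\nabla Y^\si+V^\si=\begin{cases}\si\ms K_0*\xi_\eps+\si^2\ms W,&d\le2,\\ \si\ms K_0*\xi_\eps+\si^2\ms K_0*\ms W+\si^3T+\si^4S,&d=3.\end{cases}\]
All these fields depend locally on $\xi$. To estimate them on $z+Q_3$, we may thus replace $\xi$ by its periodization from a larger fixed cube around $z$, and work on a torus. We use the Besov--H\"older spaces $C^\alpha$, the paraproduct $\prec$ and the resonant product $\circ$ of \cite{GIP}.

\subsubsection{Stochastic Estimates}

Write $f\in[a]$ if $f$ is stationary, lies in a finite sum of Wiener chaoses, and satisfies $\EE|\hat f(k)|^2\lesssim\ip k^{-a+\nu}$ for all $\nu>0$, uniformly in $\eps$. Here $\ip k=1+|k|$. By hypercontractivity, the $C^{(a-d)/2-\nu}$ norm of such an $f$ has all moments bounded \cite{MWX}.

The field $X$ has the real even multiplier $g(k)=\hat{\ms K}(k)\hat{\bar R}(\eps k)$, with $|g|\lesssim\ip k^{-2}$. So $X\in[4]$ and $\nabla X\in[2]$. For $d\le2$ this gives $\ms W\in[2]$, which is all we need.

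Let $d=3$. For $0<a,b\le3$ with $a+b>3$, we use
\[\sum_l\ip l^{-a}\ip{k-l}^{-b}\lesssim\ip k^{3-a-b+\nu}.\]
This also holds for $a>3$ if the sum is restricted to $\ip l\gtrsim\ip k$. It gives $\ms W\in[1]$ and $X'\in[5]$. The second-chaos kernel of $\nabla X'$ satisfies
\[|j(k_1,k_2)|\lesssim\ip{k_1}^{-1}\ip{k_2}^{-1}\ip{k_1+k_2}^{-1}.\]
We claim that $T\in[2]$ and $S,X\circ T\in[3]$.

\emph{The field $T$.} Its third chaos $T_3$ is in $[2]$ by the sum bound. Put $\mathbf n(l)=l\hat{\ms K}(l)$, so that $|\mathbf n|\lesssim\ip l^{-1}$ and $|\nabla\mathbf n|\lesssim\ip l^{-2}$. The first chaos $T_1$ has kernel proportional to
\[g(k)\sum_lg(l)^2\,(l\cdot k)\;l\cdot\big(\mathbf n(l+k)-\mathbf n(l)\big),\]
since the subtracted term sums to zero by oddness. Splitting at $|l|=2|k|$ bounds this kernel by $\ip k^{-1+\nu}$. So $T_1\in[2]$.

\emph{The field $S$.} Its mean is zero and its fourth chaos is in $[3]$. By Cauchy--Schwarz, its second-chaos kernel is bounded by
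\[\sum_l|j(k_1,l)||j(k_2,-l)|\lesssim(\ip{k_1}\ip{k_2})^{-3/2+\nu},\]
so that part is in $[3]$ as well.

\emph{The field $X\circ T$.} Let $\psi(l,l')$ be the multiplier of $\circ$. It vanishes unless $\ip l\asymp\ip{l'}$. Moreover $\psi(-l,l)=1$ and $|\psi(-l,l+k)-1|\lesssim\min(1,|k|/\ip l)$. The top chaoses of $X\circ T_3$ and $X\circ T_1$ are in $[3]$ by the restricted sum bound. There are two kinds of contraction of $X$ with $T_3$. Write $k=k_1+k_2$.
\begin{itemize}
\item Contracting with $\nabla X$ gives $j(k_1,k_2)\cdot\sum_lg(l)^2\,l\,(\psi(-l,l+k)-1)$, again by oddness. The sum is $O(\ip k^\nu)$.
\item Contracting with a leg of $X'$ gives a kernel bounded by
\[\ip{k_1}^{-1}\ip{k_2}^{-1}\sum_{\ip l\gtrsim\ip k}\ip l^{-3}\ip{l+k_2}^{-1}\lesssim\ip k^{-1/2}\ip{k_1}^{-1}\ip{k_2}^{-3/2+\nu}.\]
\end{itemize}
Both give elements of $[3]$. Finally, since $X(x)$ and $\nabla X(x)$ are independent,
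\[\EE[X\circ T]=\EE[XT]=-\tfrac12\EE[X^2\Delta X']=\EE[X^2(\ms W-\ms K_0*\ms W)]=-\EE[X^2\,\ms K_0*\ms W]=O(1).\]
This proves the claim.

On $\R^3$, the bound on $j$ shows that $c''_\eps=\iint w(k_1,k_2)\hat R(\eps k_1)\hat R(\eps k_2)\,dk_1dk_2$, where $w$ is symmetric and $\int|w|\,dk_2\lesssim\ip{k_1}^{-3}$. For $\eps\le\eps'$ we have $|\hat R(\eps k)-\hat R(\eps'k)|\lesssim\min(\eps'|k|,1,|\eps k|^{-h})$, with $h$ the H\"older exponent of $\bar R$. Therefore
\begin{equation}\label{csecond}
|c''_\eps-c''_{\eps'}|\le C\big(1+\log(\eps'/\eps)\big),\qquad\eps\le\eps'\le1.
\end{equation}

\subsubsection{Deterministic Estimates}

Fix $\nu=1/100$. Let $\Xi(z)$ be $2$ plus the sum of the following norms on the torus around $z$:
\begin{itemize}
\item $X$ in $C^{1/2-\nu}$, $X'$ in $C^{1-\nu}$, and $\ms K_0*\xi_\eps$, $\ms K_0*\ms W$ in $C^1$;
\item if $d\le2$, $\ms W$ in $C^{-\nu}$;
\item if $d=3$, $T$ in $C^{-1/2-\nu}$ and $S$, $X\circ T$ in $C^{-\nu}$.
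\end{itemize}
Let $Y=Y^\si-P$ with $|\si|\le1$, $P$ smooth and $|Y|\le1$. Then $e^{2Y}\in C^{1/2-\nu}$, so its product with each term of $Z^\si$ other than $T$ is classical. For $T$, paralinearization \cite[Section 2]{GIP} gives
\[e^{2Y}=2\si\,e^{2Y}\prec X+\text{a remainder in }C^{1-2\nu}.\]
The commutator lemma \cite[Lemma 2.4]{GIP} then shows that $e^{2Y}\circ T-2\si e^{2Y}(X\circ T)$ is in $C^{1/2-3\nu}$. All bounds are polynomial in the norms, so
\[\|e^{2Y}Z^\si\|_{C^{-1/2-\nu}}\le|\si|\,(\Xi(z)+\|P\|_{C^1})^K.\]
This norm controls $\|\cdot\|_{-1}$, as one sees by writing $\mc Z=(1-\Delta)(1-\Delta)^{-1}\mc Z$. The local decompositions are glued with a partition of unity. Taking $P=0$ proves part (2).

For part (1), take $\si=1$. Let $P$ be the convolution of $Y^1$ with a compactly supported smooth kernel at scale $c(\de/\Xi(\Om))^3$. Then $|Y|\le\de$ and $\|P\|_{C^1}\le(\Xi(\Om)/\de)^K$. The identity
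\[\mc Z(Y,V_\eps)=e^{2Y}Z^1-\tfrac12\nabla\cdot(e^{2Y}\nabla P)-\tfrac12e^{2Y}|\nabla P|^2\]
completes the proof.\qed

\end{document}
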